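# No finite-time rupture for no-slip thin films

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive solutions of the one-dimensional thin-film equation $u_t+(u^nu_{xxx})_x=0$ have been known since 1994 to stay positive when $n\ge 7/2$. This range excludes the physical no-slip exponent $n=3$. We prove positivity for all $n\ge n_*$, for some $n_*<3$, with no restriction on the size of the data. We also prove that positive electrified and hanging films remain smooth and positive for all time, and that for $n=3$ the limit of vanishing precursor films has constant support. The main tool is a new nonlocal Lyapunov functional.

## 1. Introduction

Let $\mathbb T$ be a circle of any length. We study the thin-film equation
$$u_t+(u^nu_{xxx})_x=0 \tag{1}$$
and the electrified film equation
$$u_t+\big(u^3(u_{xx}+Lu)_x\big)_x=0,\qquad L=\lambda(-\partial_x^2)^{1/2}-g,\qquad \lambda,g\in\mathbb R. \tag{2}$$
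Here $u$ is the film height, $\lambda$ measures the electric field and $g$ measures gravity. The exponent $3$ comes from the no-slip condition. The case $\lambda=0$, $g<0$ is the hanging film, or Hammond, equation.

These equations have no maximum principle. A positive solution stays smooth and unique as long as it does not touch zero. The basic question is whether such a *rupture* can occur in finite time.

### Previous results

Bernis and Friedman [BF] proved that positive solutions of (1) stay positive if $n\ge4$. Bertozzi, Brenner, Dupont and Kadanoff [BBDK] lowered this to $n\ge7/2$; see also [BBD, BP1], and [BP2] for destabilizing terms. For general data this is still the best known result [HJ, TC]. In the other direction, Hilder and Jansen [HJ] recently proved that rupture occurs for $0<n<1$. King and Bowen [KB] describe the critical exponent as perhaps the most important open question about (1), and their asymptotics point to the value $2$.

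For (2), Tseluiko and Papageorgiou [TP] proved an $H^1$ bound for positive smooth solutions. They also gave numerical evidence that the film does not touch down in finite time. Imbert and Mellet [IM] constructed global nonnegative weak solutions. Positivity, smoothness and uniqueness remained open.

### New results

A *positive solution* on $[0,T)$ is a distributional solution $u>0$ in $C([0,T);H^1)\cap L^2_{\rm loc}([0,T);H^3)$. We write $\|\cdot\|_p$ for the $L^p(\mathbb T)$ norm.

**Theorem 1.** *There is $n_*<3$ such that, for every $n\ge n_*$ and every strictly positive $u_0\in H^1(\mathbb T)$, equation (1) has a unique positive solution on $[0,\infty)$ with $u(0)=u_0$. It is smooth for $t>0$, and $\inf_{x,t}u>0$. If $3\le n\le 7/2$ and $u_0'\in L^3$, then*
$$\log\frac{\max u(t)}{\min u(t)}\le 2\,\|u_0'\|_{3}\,\|1/u_0\|_{3/2}\qquad\text{for all }t\ge0. \tag{3}$$

**Theorem 2.** *For all $\lambda,g\in\mathbb R$ and every strictly positive $u_0\in H^1(\mathbb T)$, equation (2) has a unique positive solution on $[0,\infty)$ with $u(0)=u_0$. It is smooth for $t>0$, and*
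$$c\,(1+t)^{-N}\le u(x,t)\le C .$$
*The exponent $N$ is universal, and $c,C>0$ depend on the data. The same holds on an interval with the Neumann and no-flux conditions of [IM].*

In particular, for cubic mobility and positive data, the weak solutions of [IM, Theorem 2] are classical and unique.

The third result concerns data with dry regions. Since Huh and Scriven [HS], one expects that a no-slip film cannot spread. The support is known to be constant for $n\ge4$ [BBD], and the same is expected for $n=3$ (see [U]). Non-spreading weak solutions can be built by a special approximation, even for $n<3$, where spreading ones also exist [BBD]. We show that for $n=3$ the unmodified equation selects non-spreading solutions when a precursor film is removed.

**Theorem 3.** *Let $n=3$, and let $u_0\ge0$ be Lipschitz and not identically zero. Let $u^\varepsilon$ be the solution of (1) with datum $u_0+\varepsilon$. Fix $T>0$. The following hold for small $\varepsilon>0$ and $0\le t\le T$, with constants independent of $\varepsilon$.*

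1. *On each compact interval contained in $\{u_0>0\}$, we have $u^\varepsilon\ge c>0$.*
2. *If $u_0=0$ on $[a_1,a_2]$ with $a_1<a_2$, then*
$$\int_{a_1+\eta}^{a_2-\eta}u^\varepsilon(x,t)\,dx\le2\sqrt\varepsilon,\qquad \eta=C|\log\varepsilon|^{-2/5}.$$

*Consequently, every locally uniform limit $u$ of a sequence $u^{\varepsilon_j}$, $\varepsilon_j\to0$, satisfies*
$$\{u_0>0\}\subset\{u(t)>0\}\subset\operatorname{supp}u_0\qquad\text{for all }t\ge0 .$$

Such limits exist and are weak solutions, by the compactness argument of [BF]. Theorem 3 makes no claim about other weak solutions. We do not compute $n_*$, and we do not reach the conjectured threshold $2$.

### The idea

For $n=3$ the strongest classical entropy is $\int u^{-3/2}$. By Hölder's inequality, a bound on $\int|u_x|^3$ would then control $\int|u_x|/u$ and exclude rupture. The energy only controls $\int u_x^2$.

We construct a monotone substitute for $\int |u_x|^3$ with the same scaling:
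$$\mathcal W(u)=\max_v\int\Big(-\kappa v^2-u^2v_x^2-\tfrac13v^6\Big)dx,\qquad \kappa=uu_{xx}-\tfrac12u_x^2 .$$
The quantity $\kappa$ is natural because $\kappa_x=uu_{xxx}$, so it is constant on each steady parabolic droplet. The maximizer satisfies a pointwise gradient bound (Lemma 7). This bound is used twice: to prove that $\mathcal W$ decreases, and to show that $\mathcal W$ and the entropy control $\int|u_x|/u$.

Optimizing over an auxiliary function is in the spirit of Perelman's functionals [P]. Reducing a dissipation inequality to polynomial positivity by adding exact derivatives follows Laugesen [L] and Jüngel and Matthes [JM]. All computations below can be checked by hand.

## 2. Preliminaries

**Lemma 4 (local theory).** *For strictly positive $u_0\in H^1$, each of (1) and (2) has a unique maximal positive solution, defined on some interval $[0,T_*)$. It conserves mass and is smooth for $t>0$. If $T_*<\infty$, then $u+1/u$ is unbounded on $\mathbb T\times[0,T_*)$.*

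*Proof.* Take $L=0$ for (1). Replace the mobility by a smooth function $a(u)>0$ that agrees with it on $[\delta,1/\delta]$ and is constant outside a compact set. The Fourier–Galerkin approximations of the modified equation conserve mass. Testing with $-u_{xx}$ and interpolating gives
$$\tfrac d{dt}\|u_x\|_2^2+c\|u_{xxx}\|_2^2\le C\|u_x\|_2^2 .$$
So they are bounded in $L^\infty H^1\cap L^2H^3$ on bounded time intervals.

Let $k\ge2$ and $E=1+\|u\|_{H^{k+2}}$. Interpolation with the $H^1$ bound gives
$$\|\partial_x^iu\|_2\le CE^{\frac{i-1}{k+1}},\qquad \|\partial_x^iu\|_\infty\le CE^{\frac{i-1/2}{k+1}}\qquad(1\le i\le k+1).$$
The same bounds hold for $\partial_x^{i-1}Lu$. Hence every term of $\partial_x^{k-1}[a(u)(u_{xxx}+Lu_x)]$ other than $a(u)\partial_x^{k+2}u$ has $L^2$ norm at most $CE^{(k+1/2)/(k+1)}$. It follows that
$$\tfrac d{dt}\|\partial_x^ku\|_2^2+cE^2\le C .$$
Since $E\ge c\|\partial_x^ku\|_2^{(k+1)/(k-1)}$, all $H^k$ norms are bounded on compact subsets of $t>0$, uniformly in the approximation. By compactness we obtain a global solution of the modified equation that is smooth for $t>0$. It is continuous in $H^1$ because $u\in L^2H^3$ and $u_t\in L^2H^{-1}$.

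If $u,\tilde u$ are two solutions in this class with the same datum, then $\psi=u-\tilde u$ has mean zero and
$$\tfrac d{dt}\|\psi_x\|_2^2\le C\big(1+\|\tilde u\|_{H^3}^2\big)\|\psi_x\|_2^2 .$$
So $\psi=0$. The solution solves the original equation while $\delta\le u\le1/\delta$. Letting $\delta\to0$ proves the lemma. ∎

We next recall the classical entropy identity [BBDK, BBD, BP1]. For smooth $u>0$, put $A=u_{xx}$ and $B=u_x^2/u$. Then
$$-u^\nu u_xu_{xxx}=u^\nu H_\nu-\Big(u^\nu u_x\big(A-\tfrac16B\big)\Big)_x,\qquad H_\nu=A^2+\big(\nu-\tfrac12\big)AB+\tfrac{1-\nu}6B^2. \tag{4}$$
The discriminant of $H_\nu$ is $(\nu+\frac12)(\nu-\frac56)$. So $H_\nu$ is positive definite for $-\frac12<\nu\le0$, and $H_{-1/2}=(A-B/2)^2$. Along (1),
$$\frac d{dt}\int u^{-s}=s(s+1)\int u^{n-2-s}u_xu_{xxx}.$$
This proves the following.

**Lemma 5.** *If $s>0$ and $n-2\le s\le n-\frac32$, then $\int u^{-s}$ is nonincreasing along positive solutions of (1).*

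## 3. The functional

Fix $\alpha\in[1,2)$ and set
$$q=\alpha+2,\qquad q'=\frac{\alpha+2}{\alpha+1},\qquad\gamma=\alpha+\frac32 .$$
The choice $\alpha=1$ suffices for (3). For strictly positive $u\in H^1$ and $v\in H^1$, define
$$\mathcal J(u,v)=\int\Big(\gamma u_x^2v^2-\frac1\alpha(uv_x-\alpha u_xv)^2-\frac\alpha q|v|^{2q/\alpha}\Big)dx,\qquad \mathcal W(u)=\sup_v\mathcal J(u,v).$$
For smooth $u$, an integration by parts gives
$$\mathcal J(u,v)=\int\Big(-\kappa v^2-\frac1\alpha u^2v_x^2-\frac\alpha q|v|^{2q/\alpha}\Big)dx. \tag{5}$$

**Lemma 6.** *The supremum is attained. The functional $\mathcal W$ is locally Lipschitz on the strictly positive functions in $H^1$, and*
$$0\le\mathcal W(u)\le\tfrac2q\,\gamma^{q/2}\|u_x\|_q^q. \tag{6}$$
*If $u$ is smooth and nonconstant, there is a smooth maximizer $v>0$. With $w=v^{2/\alpha}$, it satisfies*
$$(u^2v_x)_x=\alpha(\kappa+w^2)v,\qquad \mathcal W(u)=\tfrac2q\|w\|_q^q. \tag{7}$$

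*Proof.* We use $\int u_x^2v^2\le\|u_x\|_2^2\|v\|_\infty^2$, the inequality $\|v\|_\infty^2\le\delta\|v_x\|_2^2+C_\delta\|v\|_2^2$, and $2q/\alpha>2$. They give
$$\mathcal J(u,v)\le C-c\|v\|_{H^1}^2,$$
with constants locally uniform in $u$. The direct method gives a maximizer, and maximizers are locally uniformly bounded in $H^1$. On bounded sets,
$$|\mathcal J(u,v)-\mathcal J(\tilde u,v)|\le C\|u-\tilde u\|_{H^1},$$
so $\mathcal W$ is locally Lipschitz. Dropping the negative square and using Young's inequality gives (6).

Let $u$ be smooth and nonconstant. Then $\int\kappa=-\frac32\int u_x^2<0$, so small constants $v$ show that $\mathcal W(u)>0$. Replacing $v$ by $|v|$, we get a nonzero maximizer $v\ge0$. Its Euler–Lagrange equation is the first identity in (7). A zero of $v$ would be a double zero, forcing $v\equiv0$ by ODE uniqueness. So $v$ is positive, and hence smooth. Multiplying the equation by $v$ and integrating gives the second identity. ∎

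For constant $u$ we take $v=w=0$. In the rest of this section, $u$ is smooth, positive and nonconstant.

### Dimensionless variables

A dot denotes the **spatial** derivative $\dot F=(u/w)F_x$. Define
$$y=\frac{u_x}{w},\qquad z=\frac{uv_x}{\alpha vw},\qquad f=\dot z+(\alpha+2)z^2,\qquad \xi=y-z,\qquad Y=1-\frac{\xi^2}2 .$$
Then
$$\dot u=yu,\qquad \dot v=\alpha zv,\qquad \dot w=2zw .$$
Since $u^2v_x=\alpha uvwz$, equation (7) becomes
$$k:=\kappa/w^2=f+yz-1 .$$
Also $uu_{xx}/w^2=k+y^2/2$. Therefore
$$\dot y=f-1+\tfrac12y^2-yz,\qquad \dot z=f-(\alpha+2)z^2,\qquad \dot\xi=\gamma z^2-Y. \tag{8}$$

**Lemma 7.** *We have $|\xi|\le\sqrt2$. Moreover,*
$$\log\frac{\max u}{\min u}\le\int_{\mathbb T}\frac wu,\qquad \log\frac{\max_Iu}{\min_Iu}\le3+2\int_I\frac wu \tag{9}$$
*for every compact interval $I$. If $\alpha>1$, there are $C,N_0$ depending only on $\alpha$ such that*
$$\frac1{\min u}\le C\Big(1+\frac1{\max u}+\|w\|_q+\int u^{-3/2}\Big)^{N_0}. \tag{10}$$

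*Proof.* At a maximum or minimum of $\xi$, (8) gives $Y=\gamma z^2\ge0$. Hence $|\xi|\le\sqrt2$ everywhere. Next,
$$|y|\le|\xi|+\gamma z^2+\frac1{4\gamma}=\dot\xi+\Big(|\xi|+1-\frac{\xi^2}2\Big)+\frac1{4\gamma}\le\dot\xi+2 .$$
Multiplying by $w/u$ gives $|u_x|/u\le\xi_x+2w/u$. Integration yields (9), since the variation of $\log u$ over $\mathbb T$ is at least twice its oscillation.

For (10), let $m=\min u$. We may assume $\max u\ge e^4m$. Choose $I$ with $\min_Iu=m$ and $\max_Iu=e^4m$. Since $q'<3/2$, (9) and Hölder's inequality give
$$\frac12\le\int_I\frac wu\le\|w\|_q\Big((e^4m)^{3/2-q'}\int u^{-3/2}\Big)^{1/q'} .$$
This implies (10). ∎

Estimates (9) and (10) hold trivially for constant $u$.

### The first variation

Set
$$\tau=\frac{u^2u_{xxx}}{w^3},\qquad \ell=\alpha z(2f+yz),\qquad K=\tau+\ell .$$
From $\kappa_x=uu_{xxx}$ we get $\tau=\dot k+4zk$. Substituting (8) gives
$$\dot f=K-\big(\xi+(6+2\alpha)z\big)f-r,\qquad r=z\big(\tfrac12y^2+yz-5\big). \tag{11}$$
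By (5), the $L^2$ gradient of $\mathcal J(\cdot,v)$ at $u$, with $v$ held fixed, is
$$\mathcal M=-u(v^2)_{xx}-3u_x(v^2)_x-3u_{xx}v^2-\tfrac2\alpha uv_x^2 .$$

**Lemma 8.** $\ \mathcal M_x=-2\gamma\,u^{-2}w^{\alpha+3}(\tau+2\ell)$.

*Proof.* The four terms of $-\mathcal M$, divided by $w^{\alpha+2}/u$, are
$$2\alpha(f+\alpha z^2-yz),\qquad 6\alpha yz,\qquad 3k+\tfrac32y^2,\qquad 2\alpha z^2 .$$
Thus $\mathcal M=-u^{-1}w^{\alpha+2}(2\gamma k+Z)$, where
$$Z=2\alpha(\alpha+1)z^2+2\alpha yz+\tfrac32y^2+2\alpha .$$
Put $\rho=(2\alpha+4)z-y$. Then
$$\mathcal M_x=-u^{-2}w^{\alpha+3}\big[2\gamma(\dot k+\rho k)+\dot Z+\rho Z\big].$$
Using $\tau=\dot k+4zk$ and (8), we find
$$\dot k+\rho k=\tau+(2\alpha z-y)(f+yz-1),$$
$$\dot Z+\rho Z=2\gamma\big[(2\alpha z+y)f+2\alpha z-y+y^2z\big].$$
So the bracket in $\mathcal M_x$ equals $2\gamma(\tau+4\alpha zf+2\alpha yz^2)=2\gamma(\tau+2\ell)$. ∎

## 4. Monotonicity

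Let $d\mu=u^{n-4}w^{\alpha+6}dx$. By Lemma 8,
$$\int u^nu_{xxx}\mathcal M_x\,dx=-2\gamma\int\tau(\tau+2\ell)\,d\mu=-2\gamma\int(K^2-\ell^2)\,d\mu. \tag{12}$$
The last integrand has no sign, so we add an exact derivative. For any smooth periodic $\Phi$,
$$\int(\dot\Phi+\omega\Phi)\,d\mu=\int\big(u^{n-3}w^{\alpha+5}\Phi\big)_x\,dx=0,\qquad \omega=(2\alpha+10)z+(n-3)y .$$
We choose
$$\Phi=\xi f^2+bf+d,\qquad b=10z+3\xi z^2+z^3,\qquad d=4\xi z^2+2\xi^2z^3+4\xi z^4 .$$
By (8) and (11),
$$\int(K^2-\ell^2)\,d\mu=\int\mathcal D_{\alpha,n}\,d\mu, \tag{13}$$
where
$$\begin{aligned}\mathcal D_{\alpha,n}={}&K^2-\ell^2+\Phi_f\big[K-(\xi+(6+2\alpha)z)f-r\big]\\&+\Phi_z\big[f-(\alpha+2)z^2\big]+\Phi_\xi\big[\gamma z^2-Y\big]+\omega\Phi .\end{aligned}$$
We now regard $\mathcal D_{\alpha,n}$ as a polynomial in independent real variables $K,f,z,\xi$, with $y=\xi+z$ and $Y=1-\xi^2/2$. Put
$$\mathbf e=(K,\ f,\ zf,\ z,\ z^2,\ z^3).$$

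**Lemma 9.** *There are $c,\delta_0>0$ such that*
$$\mathcal D_{\alpha,n}\ge c|\mathbf e|^2\qquad\text{whenever }|\xi|\le\sqrt2,$$
*provided that either $\alpha=1$ and $3\le n\le\frac72$, or $|\alpha-1|+|n-3|\le\delta_0$.*

We call these pairs $(\alpha,n)$ *admissible*.

*Proof.* **Step 1: expansion for $\alpha=1$.** Put $j=\frac52z^2-Y$. Completing the square in $K$ gives
$$\mathcal D_{1,n}=\big(K+\xi f+\tfrac12b\big)^2+Pf^2+Qzf+Rz^2, \tag{14}$$
where
$$\begin{aligned}
P&=-4z^2-\xi^2-2\xi(\xi+8z)+b_z+j+\omega\xi,\\
Qz&=-4yz^3-(2\xi+8z)b-2\xi r-3z^2b_z+d_z+jb_\xi+\omega b,\\
Rz^2&=-y^2z^4-\tfrac14b^2-br-3z^2d_z+jd_\xi+\omega d .
\end{aligned}$$
We claim that, for $n=3$ and $n=7/2$,
$$P\ge c(1+z^2),\qquad R-\frac{Q^2}{4P}\ge c(1+z^4). \tag{15}$$
We use $0\le Y\le1$ and the following form of the Cauchy–Schwarz inequality. If $P=\sum p_ix_i^2>0$ with $p_i>0$, and $Q=\sum x_iq_i$, then
$$\frac{Q^2}{4P}\le\sum \frac{q_i^2}{4p_i}.$$
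In both cases $(x_i)=(y,z,1,\sqrt Y)$.

**Step 2: $n=3$.** Expanding gives
$$\begin{aligned}
P&=9-\tfrac52\xi^2+2\xi z+\tfrac32z^2,\\
Q&=-\tfrac32z^3+\xi z^2+\big(7-\tfrac52\xi^2\big)z-2\xi-\xi^3,\\
R&=\tfrac{29}4z^4-\big(9+\tfrac74\xi^2\big)z^2+\tfrac12\xi^3z+21-3\xi^2 .
\end{aligned}$$
We rewrite the first two as
$$P=y^2+\tfrac12z^2+2+7Y,$$
$$Q=y(z^2-2)+z\big(4-\tfrac52z^2\big)-2\xi+Y(5z+2\xi).$$
Hence
$$\begin{aligned}
R-\frac{Q^2}{4P}&\ge R-\tfrac14(z^2-2)^2-\tfrac12\big(4-\tfrac52z^2\big)^2-\tfrac12\xi^2-\tfrac1{28}Y(5z+2\xi)^2\\
&=\tfrac{31}8z^4-\tfrac32z^2+\tfrac12\xi^3z+5+Y\Big[\tfrac72z^2+7-\tfrac1{28}(5z+2\xi)^2\Big].
\end{aligned}$$
The last bracket is nonnegative because $(5z+2\xi)^2\le50z^2+16$. Also $|\frac12\xi^3z|\le\sqrt2|z|\le\frac12z^2+1$. So the expression is at least $3z^4-2z^2+4$, and (15) follows.

**Step 3: $n=7/2$.** The increase of $\omega$ adds $y\xi/2$, $yb/2$ and $yd/2$ to $P$, $Qz$ and $Rz^2$ respectively. Thus
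$$\begin{aligned}
P&=9-2\xi^2+\tfrac52\xi z+\tfrac32z^2,\\
Q&=-z^3+3\xi z^2+(12-\xi^2)z+3\xi-\xi^3,\\
R&=\tfrac{29}4z^4+2\xi z^3+\big(\tfrac54\xi^2-9\big)z^2+\big(2+\tfrac32\xi^2\big)\xi z+21-\xi^2 .
\end{aligned}$$
Now
$$P=\tfrac54y^2+\tfrac14z^2+\tfrac52+\tfrac{13}2Y,$$
$$Q=y(z^2+3)+z(2-2z^2)+(2\xi z^2-2\xi+5z)+2Yy .$$
Hence
$$\begin{aligned}
R-\frac{Q^2}{4P}&\ge R-\tfrac15(z^2+3)^2-(2-2z^2)^2-\tfrac1{10}(2\xi z^2-2\xi+5z)^2-\tfrac2{13}Yy^2\\
&=\big(\tfrac{61}{20}-\tfrac25\xi^2\big)z^4+\big(\tfrac{41}{20}\xi^2-\tfrac{47}{10}\big)z^2+\big(4+\tfrac32\xi^2\big)\xi z+\tfrac{76}5-\tfrac75\xi^2-\tfrac2{13}Yy^2 .
\end{aligned}$$
We have
$$\big|(4+\tfrac32\xi^2)\xi z\big|\le7|\xi z|\le2\xi^2z^2+\tfrac{49}8,\qquad Yy^2\le2z^2+2Y\xi^2\le 2z^2+1 .$$
So the expression is at least $2z^4-6z^2+6=2(z^2-\frac32)^2+\frac32$, and (15) follows.

**Step 4: conclusion.** Let $n\in\{3,\frac72\}$. By (14) and (15), $\mathcal D_{1,n}$ controls each of
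$$z^2+z^6,\qquad P\Big(f+\frac{Qz}{2P}\Big)^2,\qquad \big(K+\xi f+\tfrac12b\big)^2 .$$
Since $Q^2z^2/(4P)\le Rz^2\le C(z^2+z^6)$, it also controls $(1+z^2)f^2$, and then $K^2$. Thus $\mathcal D_{1,n}\ge c|\mathbf e|^2$. Because $\mathcal D_{1,n}$ is affine in $n$, this holds for all $n\in[3,\frac72]$.

For general $(\alpha,n)$, the only monomials in $K,f,z$ that occur in $\mathcal D_{\alpha,n}$ are
$$K^2,\quad Kf,\quad Kz^i\ (1\le i\le3),\quad f^2z^i\ (0\le i\le2),\quad fz^i\ (1\le i\le4),\quad z^i\ (2\le i\le6).$$
Each is a product of two entries of $\mathbf e$, and its coefficient is a polynomial in $\xi,\alpha,n$. So for $|\xi|\le\sqrt2$ and $(\alpha,n)$ near $(1,3)$,
$$|\mathcal D_{\alpha,n}-\mathcal D_{1,3}|\le C\big(|\alpha-1|+|n-3|\big)|\mathbf e|^2 .$$
This proves the remaining case. ∎

**Proposition 10.** *Let $(\alpha,n)$ be admissible. Let $u>0$ and $h$ be smooth and satisfy*
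$$u_t+\big(u^n(u_{xxx}+h)\big)_x=0 .$$
*Then $\mathcal W(u(t))$ is locally Lipschitz in $t$, and for almost every $t$,*
$$\frac d{dt}\mathcal W(u)\le C\int u^nw^\alpha h^2\,dx. \tag{16}$$
*In particular, $\mathcal W$ is nonincreasing along positive solutions of (1).*

*Proof.* Lipschitz continuity follows from Lemma 6. Let $t$ be a point of differentiability, and let $v$ be the maximizer chosen at time $t$. The function $s\mapsto\mathcal W(u(s))-\mathcal J(u(s),v)$ is nonnegative and vanishes at $s=t$. Hence
$$\frac d{dt}\mathcal W(u)=\int\mathcal Mu_t=\int u^n(u_{xxx}+h)\mathcal M_x .$$
If $u(t)$ is constant, then $v=0$ and this vanishes.

Otherwise, put $\tau_1=u^2h/w^3$. By Lemma 7, $|\xi|\le\sqrt2$, so Lemma 9 applies and $|\tau+2\ell|=|K+\ell|\le C|\mathbf e|$. Lemma 8, (12) and (13) then give
$$\frac d{dt}\mathcal W(u)\le\int\big(-c|\mathbf e|^2+C|\tau_1||\mathbf e|\big)d\mu\le C\int\tau_1^2\,d\mu .$$
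This is (16). For (1), monotonicity extends to $t=0$ because $\mathcal W$ is continuous in $H^1$. ∎

Fix once and for all $\alpha_*\in(1,2)$ so close to $1$ that, with
$$n_*=\frac32+\frac{\alpha_*+2}{\alpha_*+1}<3,$$
the pair $(\alpha_*,n)$ is admissible for every $n\in[n_*,3]$. This is possible because $n_*\to3$ as $\alpha_*\to1$.

## 5. Proof of Theorem 1

Take $\alpha=1$ if $3\le n\le\frac72$, and $\alpha=\alpha_*$ if $n_*\le n<3$. In both cases $n-2\le q'\le n-\frac32$. So $\|1/u\|_{q'}$ is nonincreasing by Lemma 5.

Let $0<t_0\le t<T_*$. Proposition 10, (6) and (7) give
$$\|w(t)\|_q\le\sqrt\gamma\,\|u_x(t_0)\|_q. \tag{17}$$
By (9) and Hölder's inequality,
$$\log\frac{\max u(t)}{\min u(t)}\le\|w(t)\|_q\|1/u(t)\|_{q'}\le\sqrt\gamma\,\|u_x(t_0)\|_q\,\|1/u(t_0)\|_{q'} .$$
Since mass is conserved, $u$ is bounded above and away from zero, uniformly on $[0,T_*)$. Lemma 4 gives $T_*=\infty$.

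If $u_0'\in L^q$, we may take $t_0=0$. For $\alpha=1$ we have $q=3$, $q'=\frac32$ and $\sqrt\gamma<2$, which gives (3).

For $n>\frac72$ the classical argument applies. Both $\|u_x\|_2$ and $\int u^{3/2-n}$ are nonincreasing, so $\int|u_x|/u\le\|u_x\|_2\|1/u\|_2$ stays bounded. ∎

## 6. Proof of Theorem 2

Take $\alpha=\alpha_*$ and fix $t_0\in(0,T_*)$. We work on $[t_0,T_*)$, with constants independent of $t$.

**Step 1: energy.** This step and the next are as in [TP, IM]. The energy $\frac12\int(u_x^2-uLu)$ has time derivative $-\int u^3(u_{xxx}+Lu_x)^2\le0$. Splitting into low and high Fourier modes gives
$$\Big|\int uLu\Big|\le\tfrac12\|u_x\|_2^2+C\|u\|_1^2 .$$
Since $\|u\|_1$ is conserved, $\|u\|_{H^1}+\|u\|_\infty\le C$.

**Step 2: an $H^2$ bound.** We have
$$\frac12\frac d{dt}\int\frac1u=-\|u_{xx}\|_2^2-\int u_{xx}Lu\le-\frac12\|u_{xx}\|_2^2+C .$$
Therefore
$$\int_{t_0}^t\|u\|_{H^2}^2\,ds\le C(1+t). \tag{18}$$

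**Step 3: the endpoint entropy.** Let $S=\int u^{-3/2}$ and $\beta=u_{xx}-u_x^2/(2u)$. Then $(u^{-1/2}u_x)_x=u^{-1/2}\beta$. By (4) with $\nu=-\frac12$,
$$\frac{dS}{dt}=\frac{15}4\int u^{-1/2}u_x(u_{xxx}+Lu_x)=-\frac{15}4\int u^{-1/2}\beta(\beta+Lu).$$
Hence
$$\frac{dS}{dt}\le\int u^{-1/2}(Lu)^2\le S^{1/3}\|Lu\|_3^2\le CS^{1/3}\|u\|_{H^2}^2 .$$
By (18), $S\le C(1+t)^{3/2}$.

**Step 4: the new functional.** When $u(t)$ is nonconstant,
$$(uw)_x=w^2(y+2z)=3u_xw-2\xi w^2 .$$
Step 1 and $|\xi|\le\sqrt2$ give
$$\|uw\|_\infty\le C\int\big(uw+|u_x|w+w^2\big)\le C\big(1+\|w\|_q^2\big)\le C(1+\mathcal W)^{2/q}.$$
This bound is trivial when $u(t)$ is constant. Apply (16) with $h=Lu_x$, writing $u^3w^\alpha=u^{3-\alpha}(uw)^\alpha$:
$$\frac{d\mathcal W}{dt}\le C(1+\mathcal W)^{2\alpha/q}\|u\|_{H^2}^2 .$$
Since $\alpha<2$, we have $2\alpha/q<1$. Integrating with (18) gives
$$\|w\|_q\le C(1+t)^{1/(2-\alpha)} .$$

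**Step 5: conclusion.** The maximum of $u$ is at least its conserved mean. So (10) and Steps 3 and 4 give $\min u(t)\ge c(1+t)^{-N}$, where $N$ depends only on $\alpha_*$. Lemma 4 gives $T_*=\infty$.

**The Neumann problem.** The operator $I$ of [IM] acts on $(0,1)$ by $I\cos(k\pi x)=-k\pi\cos(k\pi x)$. Under even reflection to $\mathbb R/2\mathbb Z$ it becomes $-(-\partial_x^2)^{1/2}$. Even data give even solutions, by uniqueness, and these satisfy both boundary conditions.

Finally, consider a weak solution from [IM, Theorem 2] with mobility $u^3$ and $u_0>0$. It is continuous and belongs to $L^\infty H^1$. On a time interval $[0,T]$ where it is positive, that theorem gives $(u_{xx}-Iu)_x\in L^2L^2$, and $u_x=0$ at the endpoints. It follows successively that $u\in L^2H^2$, $Iu\in L^2H^1$ and $u\in L^2H^3$. Its even extension is therefore a positive solution in our sense, and it coincides with ours on $[0,T]$. By continuity it has no first zero, so the two solutions coincide throughout. ∎

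## 7. Proof of Theorem 3

We need one elementary inequality.

**Lemma 11.** *For smooth $u>0$ on $\mathbb T$, let*
$$\theta=\|u_x\|_\infty,\qquad \Lambda=\log\frac{\max u}{\min u},\qquad D=\int u^3u_{xxx}^2 .$$
*Then $\theta^5\le32\Lambda D$.*

*Proof.* Assume $\theta>0$. After a reflection, $u_x(x_0)=-\theta$ at some point $x_0$. There $u_{xx}=0$, so $\kappa(x_0)=-\theta^2/2$. Let $x_1>x_0$ be the first point where $\kappa=-\theta^2/4$. It exists within one period, because $\kappa\ge0$ at a minimum of $u$.

On $[x_0,x_1]$ we have $uu_{xx}=\kappa+u_x^2/2<0$ wherever $u_x=-\theta/2$. So $u_x\le-\theta/2$ on this interval, and $\int_{x_0}^{x_1}dx/u\le2\Lambda/\theta$. Since $\kappa_x=uu_{xxx}$,
$$\frac{\theta^4}{16}=\Big(\int_{x_0}^{x_1}uu_{xxx}\Big)^2\le \frac{2\Lambda D}\theta .\qquad∎$$

Write $u=u^\varepsilon$ and take $\alpha=\alpha_*$. The energy identity, (17) with $t_0=0$, and Lemma 5 give
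$$\|u\|_\infty+\|w\|_q+\int_0^\infty D\,dt\le C,\qquad \int u^{-3/2}\le C\varepsilon^{-3/2}. \tag{19}$$

**Proof of part 1.** Let $I\subset\{u_0>0\}$ be a compact interval of positive length. Choose a smooth $\zeta\ge0$ supported in $\{u_0>0\}$ and equal to $1$ on $I$. Put $s=q'$ and $\nu=1-s\in(-\frac12,0)$. We use a local entropy estimate, as in [BBD]:
$$\frac d{dt}\int\zeta^4u^{-s}=s(s+1)\int\zeta^4u^\nu u_xu_{xxx}-s\int(\zeta^4)_xu^{\nu+1}u_{xxx}.$$
By (4) and integration by parts, the right side is at most
$$-c\int\zeta^4u^\nu(A^2+B^2)+C\int u^\nu\big(\zeta^3|u_x|+\zeta^2u\big)\big(|A|+B\big).$$
Since $\zeta|u_x|\le\delta\zeta^2B+C_\delta u$, Young's inequality bounds this by $C\int u^{\nu+2}\le C$.

Thus $\int_Iu^{-q'}\le C$ on $[0,T]$, which gives $\max_Iu\ge c$. With (19) it also gives $\int_Iw/u\le C$. The second inequality in (9) now yields $\min_Iu\ge c$.

**Proof of part 2.** We make the logarithmic divergence of [HS] quantitative; compare [GO] for models with slip. By (10) and (19), $\min u\ge c\varepsilon^{3N_0/2}$. Hence $\Lambda\le C|\log\varepsilon|$, and Lemma 11 gives
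$$\int_0^T(1+\theta)\,dt\le C|\log\varepsilon|^{1/5}. \tag{20}$$

Lift $u$ to $\mathbb R$ and define the mass coordinate $M$ by
$$M_x=u,\qquad M_t=-u^3u_{xxx},\qquad M(a_1,0)=0 .$$
It is continuous for $t\ge0$ and smooth for $t>0$. Let $X(\cdot,t)$ be the inverse of $M(\cdot,t)$, and put $U(m,t)=u(X(m,t),t)$. Then $X_t=u^2u_{xxx}$ and $dm=u\,dx$. When $2\sqrt\varepsilon\le\int u_0$, it follows that
$$\int_{-\sqrt\varepsilon}^{\sqrt\varepsilon}\frac{X_t^2}{U^2}\,dm\le D(t). \tag{21}$$

Put $\sigma=(a_2-a_1)/2$, $m_0=2\sigma\varepsilon$ and $m_1=\sqrt\varepsilon$. For $m\in[m_0,m_1]$ we have $X(-m,0)\le a_1$ and $X(m,0)\ge a_2$. Let $\chi(m,t)$ be the indicator of the condition
$$X(m,t)-X(-m,t)\ge\sigma .$$
Suppose $\chi=1$, and let $H$ be either of the heights $U(\pm m,t)$. The mass between the two points is $2m$, and $|u_x|\le\theta$. Hence $2m\ge\frac12H\min(H/\theta,\sigma)$, which gives
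$$\chi\,U(\pm m,t)^2\le Cm\,(1+\theta(t)). \tag{22}$$

Define
$$\Delta(m)=\int_0^T\chi(m,t)\big(|X_t(m,t)|+|X_t(-m,t)|\big)\,dt .$$
By the Cauchy–Schwarz inequality and (19)–(22),
$$\int_{m_0}^{m_1}\Delta(m)\frac{dm}m\le C\int_0^TD^{1/2}\Big((1+\theta)\log\frac{m_1}{m_0}\Big)^{1/2}dt\le C|\log\varepsilon|^{3/5}.$$
For small $\varepsilon$ we have $\log(m_1/m_0)\ge\frac13|\log\varepsilon|$. So some $m\in[m_0,m_1]$ satisfies
$$\Delta(m)\le\eta:=C|\log\varepsilon|^{-2/5}<\sigma .$$

For this $m$, the distance between $X(-m,t)$ and $X(m,t)$ is initially at least $2\sigma$. It can decrease by at most $\eta$ before reaching $\sigma$, so it never reaches $\sigma$. Thus $\chi=1$ on $[0,T]$, and each of the two points moves by at most $\eta$. The interval $[a_1+\eta,a_2-\eta]$ stays between them, and therefore carries mass at most $2m\le2\sqrt\varepsilon$.

The statement about limits follows from parts 1 and 2 by letting $\varepsilon\to0$. ∎
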